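\documentclass[12pt]{amsart}
\usepackage{url,hyperref,amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ret}{Ret}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cNq}{\mathcal{N}_q}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Mloc}{\mathcal{M}_{\mathrm{loc}}}
\numberwithin{equation}{section}

\title[Solvable groups and the UCT]{C*-algebras generated by representations of solvable groups satisfy the UCT}
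\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The C*-algebra generated by an irreducible representation of a finitely generated virtually nilpotent group is known to satisfy the universal coefficient theorem (UCT). We prove the UCT for the C*-algebra generated by any unitary representation of any countable virtually solvable group. More generally, we prove it for every quotient of a twisted crossed product of a separable type I C*-algebra by such a group. Hence $\cZ$-stability is the only obstruction to the classification of a simple C*-algebra generated by a representation of a solvable group.
\end{abstract}
\maketitle

\section{Introduction}
The classification of simple nuclear C*-algebras has now reached a definitive form. A unital, separable, simple, nuclear C*-algebra is determined by its Elliott invariant once it passes two tests: it must absorb the Jiang--Su algebra $\cZ$, and it must satisfy the universal coefficient theorem (UCT) of Rosenberg and Schochet (see Theorem \ref{thm:class}). For a naturally occurring family of C*-algebras, the first task is therefore to decide these two properties. We settle the second one for all C*-algebras generated by unitary representations of solvable groups.

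The study of these algebras through classification began with the irrational rotation algebras, which come from the Heisenberg group \cite{EE}, and continued with higher dimensional noncommutative tori \cite{Phillips}. Eckhardt and McKenney \cite{EM} proved finite nuclear dimension for finitely generated nilpotent groups. Eckhardt, Kleski and McKenney \cite{EKM} then classified the algebras generated by faithful irreducible representations of $UT(4,\Z)$. They obtained the UCT from an explicit crossed product decomposition. Eckhardt and Gillaspy \cite{EG} proved the UCT for irreducible representations of all finitely generated nilpotent groups. The virtually nilpotent case was posed as a question in \cite{EGM} and answered by Eckhardt \cite{Eck}. Since then the regularity theory has moved ahead of the UCT: Eckhardt and Wu \cite{EW} proved finite nuclear dimension for all virtually polycyclic groups and for some other solvable groups.

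The full C*-algebra of an amenable group satisfies the UCT \cite{HK,Tu}, but this says nothing directly about its quotients. Indeed, every separable nuclear C*-algebra is a quotient of its cone, which satisfies the UCT. The proofs in \cite{EG,Eck} rest on a precise knowledge of the traces of virtually nilpotent groups. For a solvable group a primitive ideal need not come from a trace. There may also be uncountably many subgroups, so the stabilizers that appear in a Mackey analysis need not be constant on any open set.

Our main result, Theorem \ref{thm:main}, is the following. \emph{Let $G$ be a countable group whose finitely generated subgroups are virtually solvable, with a twisted action on a separable type \textup{I} C*-algebra $D$. Then every quotient of $D\rtimes G$ satisfies the UCT.} There is no restriction on the derived length, the rank or the torsion of $G$. Taking $D=\mathbb{C}$, we see that $C^*(\pi(G))$ satisfies the UCT for every unitary representation $\pi$ of $G$. This covers all countable solvable groups and all countable amenable linear groups. In Section \ref{sec:class} we deduce that a simple $C^*(\pi(G))$ is classifiable exactly when it is $\cZ$-stable. With \cite{EW}, this classifies all infinite dimensional simple quotients for virtually polycyclic groups.

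Here is an outline of the proof. We descend the derived series. The Baum--Connes conjecture removes the part of the group that gives a genuine crossed product. What remains is a finite extension of a group $N$ whose representations, on the subquotient under study, stay irreducible on a normal subgroup $L$. Finite extensions are the delicate case, since the UCT problem itself reduces to crossed products by finite cyclic groups \cite{BS}. So we must pass from $L$ to $[L,L]$ while carrying the finite extension along. The obstacle is that $L/[L,L]$ may have infinite rank and a complicated action of $N$. The main new step, in Section \ref{sec:hom}, is a rigidity statement. After cutting down to a suitable hereditary subalgebra, a finite index subgroup of $N$ acts trivially on the part of $L/[L,L]$ that survives. In Section \ref{sec:fg} we use this to approximate the hereditary subalgebra by algebras to which Baum--Connes applies again. We never describe the primitive ideal space.

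We finish with Section \ref{sec:limits}, which shows that $\cZ$-stability can fail for metabelian groups and discusses the limits of the main theorem.

\section{Preliminaries}
Groups are countable and discrete, unless they are introduced as dual groups. Ideals are closed and two-sided. We first record the classification theorem; see \cite{CGSTW} for its history.

\begin{theorem}[See \cite{GLN,EGLN,TWW,CGSTW}]\label{thm:class}
Two unital, separable, simple, nuclear, $\cZ$-stable C*-algebras satisfying the UCT are isomorphic if and only if their Elliott invariants are isomorphic. Those with a tracial state are approximately subhomogeneous.
\end{theorem}

We call a C*-algebra \textbf{classifiable} if it satisfies the hypotheses of Theorem \ref{thm:class}.

\subsection{The bootstrap class}
Let $\cN$ be the class of separable nuclear C*-algebras that satisfy the UCT. It contains the separable type I algebras. It is closed under Morita equivalence, direct summands and countable inductive limits. If two terms of a short exact sequence of separable nuclear C*-algebras lie in $\cN$, then so does the third \cite{RS}. We also need the following consequence of the strong Baum--Connes conjecture. Twisted actions reduce to ordinary ones by the stabilization trick \cite{PR}, which is compatible with restriction to subgroups.

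\begin{theorem}[Higson and Kasparov \cite{HK}, Meyer and Nest {\cite[Section 9]{MN}}]\label{thm:BC}
Suppose an amenable group $\Gamma$ has a twisted action on a separable nuclear C*-algebra $B$. If $B\rtimes F\in\cN$ for every finite subgroup $F\leq\Gamma$, then $B\rtimes\Gamma\in\cN$.
\end{theorem}

\begin{definition}
Let $\cNq$ be the class of C*-algebras all of whose quotients lie in $\cN$.
\end{definition}

By the permanence properties above, $\cNq$ is closed under quotients, ideals, Morita equivalence, hereditary subalgebras and closures of countable increasing unions.

\begin{lemma}\label{lem:series}
Let $B$ be separable and nuclear. If every nonzero quotient of $B$ has a nonzero hereditary subalgebra in $\cN$, then $B\in\cNq$.
\end{lemma}
\begin{proof}
The hypothesis passes to quotients, so it is enough to show that $B\in\cN$. By separability and Zorn's lemma there is an ideal $J$ of $B$ that is maximal among the ideals in $\cN$. If $J\neq B$, then a nonzero hereditary subalgebra of $B/J$ in $\cN$ generates an ideal in $\cN$. Its preimage in $B$ contradicts maximality.
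\end{proof}

\subsection{Subquotients of crossed products}
Until Theorem \ref{thm:main} we fix a virtually solvable group $G$ acting on a unital separable type I C*-algebra $D$. For $H\leq G$ we set
\[
A_H=D\rtimes H\subseteq D\rtimes G .
\]
These algebras are unital, separable and nuclear. We denote the canonical unitaries by $u_g$, and we write $\sigma(g)=\sigma(u_g)$ for a representation $\sigma$. If $g$ normalizes $H$, it acts on ideals and representations of $A_H$ by $gI=u_gIu_g^*$ and $g\sigma=\sigma\circ\Ad u_g^*$. We often use the following standard fact.
\begin{itemize}
\item[(E)] Every irreducible representation of a C*-subalgebra is contained in the restriction of an irreducible representation of the larger algebra.
\end{itemize}

Let $N\trianglelefteq P\leq G$, and let $Y\subseteq\Prim(A_N)$ be locally closed and $P$-invariant. Then $Y=\Prim(J/I)$ for $P$-invariant ideals $I\subseteq J$ of $A_N$, and we put
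\[
A_N[Y]=J/I,\qquad A_P[Y]=\overline{JA_P}\big/\overline{IA_P}.
\]
The algebra $A_P[Y]$ is a twisted crossed product of $A_N[Y]$ by $P/N$ \cite{PR}. Invariant open subsets of $Y$ give ideals of $A_P[Y]$, and their complements give the corresponding quotients. A \textbf{representation in $Y$} is an irreducible representation of $A_N$ whose kernel lies in $Y$.

\begin{definition}
We call $(P,N,Y)$ a \textbf{triple} if in addition $N$ is solvable and has finite index in $P$. For $L\leq N$, we say that $Y$ is \textbf{$L$-irreducible} if every representation in $Y$ remains irreducible on $A_L$.
\end{definition}

We will prove the following statements by induction on $k\geq0$.
\begin{itemize}
\item[(U$_k$)] Let $(P,N,Y)$ be a triple, and let $L\leq N$ be a normal subgroup of $P$ of derived length at most $k$. If $Y$ is $L$-irreducible, then $A_P[Y]\in\cNq$.
\end{itemize}

The next two lemmas make such statements local. The first is in the spirit of Rieffel's work on actions of finite groups \cite{Rieffel}.

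\begin{lemma}\label{lem:local}
Let $(P,N,Y)$ be a triple. Suppose that every nonempty, invariant, locally closed subset of $Y$ has a nonempty, invariant, relatively open subset $W$ with $A_P[W]\in\cN$. Then $A_P[Y]\in\cNq$.
\end{lemma}
\begin{proof}
The proof of Lemma \ref{lem:series}, applied to invariant open sets, shows that $A_P[Y']\in\cN$ for every invariant locally closed $Y'\subseteq Y$. Let $J$ be a proper ideal of $A_P[Y]$. By Lemma \ref{lem:series} it suffices to find a nonzero ideal of $A_P[Y]/J$ in $\cN$. Replacing $Y$ by a closed subset, we may assume $J\cap A_N[Y]=0$. We will find a nonempty invariant open set $W$ such that $J\cap A_P[W]$ is a direct summand of $A_P[W]$. The complementary summand is then the required ideal.

Let $n=[P:N]$, and let $\Phi:A_P[Y]\to A_N[Y]$ be the canonical expectation. The Cauchy--Schwarz inequality gives $x\leq n\Phi(x)$ for $x\geq0$. Let $(e_i)$ be an increasing sequential approximate unit for $J$.

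Let $\sigma$ be a representation in $Y$. The induced representation $\Ind\sigma$ of $A_P[Y]$ restricts to $\bigoplus_{t\in P/N}t\sigma$ on $A_N[Y]$. The operators $\Ind\sigma(e_i)$ converge strongly to a projection $e$ that commutes with $\Ind\sigma$. By Schur's lemma the $n$ diagonal entries of $e$ are scalars. They have a common value $d(\sigma)$, because $e$ commutes with unitaries that permute the summands transitively. The commutant of $\bigoplus_tt\sigma$ is a direct sum of matrix algebras, and $nd(\sigma)$ is the trace of $e$ there. So $nd(\sigma)$ is an integer. Moreover, $\sigma(\Phi(e_i))$ increases strongly to $d(\sigma)1$.

Thus $d(\sigma)=\sup_i\|\sigma(\Phi(e_i))\|$ defines an invariant lower semicontinuous function on $Y$ with finitely many values. It attains its maximum $d$ on an invariant open set $W$. For $a\in A_N[W]$, the positive elements $a^*(d-\Phi(e_i))a$ decrease to zero in every pure state. By Bauer's maximum principle and Dini's theorem they tend to zero in norm. For $j\geq i$ we get
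\[
\|(e_j-e_i)a\|^2\leq\|a^*(e_j-e_i)a\|\leq n\|a^*\Phi(e_j-e_i)a\|\longrightarrow0 .
\]
Hence $(e_ib)$ converges in norm for every $b\in A_P[W]$. The limit lies in $J\cap A_P[W]$, and $b-\lim e_ib$ annihilates $J$. This is the required decomposition.
\end{proof}

Call $\p\in Y$ a \textbf{regular point} of $Y$ if for every $a\in A_N$ the function $\q\mapsto\|a+\q\|$ on $Y$ is continuous at $\p$. These functions are lower semicontinuous, $A_N$ is separable, and $Y$ is a Baire space \cite[3.3.2, 3.4.13]{Dix}. Therefore the regular points are dense in $Y$.

\begin{lemma}\label{lem:stab}
Let $(P,N,Y)$ be a triple, and let $\p$ be a regular point of $Y$ with stabilizer $P'$ in $P$. Then $\p$ has a $P'$-invariant open neighborhood $V$ in $Y$ such that $A_{P'}[W]$ is Morita equivalent to $A_P[PW]$ for every $P'$-invariant open $W\subseteq V$.
\end{lemma}
\begin{proof}
The orbit of $\p$ is a finite set of regular points. Distinct regular points are separated by one of the norm functions, so they have disjoint neighborhoods. Since $N$ acts trivially on $Y$, we can choose a $P'$-invariant $V$ with $gV\cap V=\emptyset$ for all $g\notin P'$. Then $A_{P'}[W]$ is the full hereditary subalgebra of $A_P[PW]$ generated by $A_N[W]$.
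\end{proof}

\subsection{Local multipliers}
Let $C\subseteq B(\cH)$ be an irreducible C*-algebra. Each nonzero ideal $J$ of $C$ is irreducible, so its multiplier algebra $\mathcal{M}(J)$ lies in $B(\cH)$. The closure of the directed union of these algebras is the local multiplier algebra $\Mloc(C)$. Every automorphism of $C$ extends canonically to $\Mloc(C)$. The following result is a combination of three classical theorems.

\begin{theorem}\label{thm:OP}
Let $C\subseteq B(\cH)$ be separable and irreducible, and let $v\in B(\cH)$ be a unitary with $vCv^*=C$. Suppose $\Ad v$ fixes every point of a nonempty open subset of the spectrum $\widehat{C}$. Then $v\in\Mloc(C)$.
\end{theorem}
\begin{proof}
By Olesen and Pedersen \cite[Theorem 6.6]{OP} (see also \cite[Section 2]{KM}), the automorphism $\Ad v$ is not properly outer. That is, there are a nonzero invariant ideal $J$ and a unitary $w\in\mathcal{M}(J)$ with $\|\Ad(w^*v)|_J-\mathrm{id}_J\|<2$. By Kadison and Ringrose \cite{KR}, such an automorphism is the exponential of a $*$-derivation of $J$. By Pedersen \cite{Ped}, every derivation of a separable C*-algebra is implemented by a local multiplier. So $e^{-ih}w^*v$ commutes with $J$ for some self-adjoint $h\in\Mloc(J)=\Mloc(C)$. It is therefore a scalar.
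\end{proof}

\section{The dual action}
Let $M\trianglelefteq L\leq G$ with $L/M$ abelian. The compact dual group $K$ of $L/M$ acts on $A_L$ by $\chi(du_g)=\chi(g)du_g$, and the fixed point algebra is $A_M$. For an irreducible representation $\sigma$ of $A_L$, define
\[
K_\sigma=\{\chi\in K:\chi(\ker\sigma)=\ker\sigma\},\qquad
L_\sigma=\{g\in L:\chi(g)=1\text{ for all }\chi\in K_\sigma\}.
\]
The group $K_\sigma$ is closed, so it is the dual of $L/L_\sigma$. The next lemma uses ideas from the theory of the Connes spectrum \cite{OP}.

\begin{lemma}\label{lem:dual}
Let $\sigma$ be an irreducible representation of $A_L$, and let $g\in L_\sigma$.
\begin{enumerate}
\item Every nonzero ideal of $\sigma(A_L)$ has nonzero intersection with $\sigma(A_M)$.
\item We have $\sigma(g)\in\sigma(A_M)''$.
\item There is a finite set $\Omega\subseteq A_L$ such that $g\in L_{\sigma'}$ whenever $\sigma'$ is irreducible and $\big|\|\sigma'(x)\|-\|\sigma(x)\|\big|<1/4$ for all $x\in\Omega$.
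\end{enumerate}
\end{lemma}
\begin{proof}
Put $\p=\ker\sigma$. Let $I\supseteq\p$ be an ideal and let $X\subseteq K$ be compact. We claim that
\begin{equation}\label{eq:compact}
\bigcap_{\chi\in X}\chi(I)\subseteq\p\quad\Longrightarrow\quad I=\p\ \text{ and }\ X\cap K_\sigma\neq\emptyset .
\end{equation}
The action of $K$ on $\Prim(A_L)$ is jointly continuous, so $X\cdot\mathrm{hull}(I)$ is closed. The left side of \eqref{eq:compact} says that $\p$ belongs to this set. Thus $\chi(\p)\subseteq\chi(I)\subseteq\p$ for some $\chi\in X$. Now $\{\chi:\chi(\p)\subseteq\p\}$ is a closed subsemigroup of a compact group, so it is a group. Hence $\chi(\p)=\p$ and $I=\p$, as claimed.

(1) Let $I\supsetneq\p$. By \eqref{eq:compact}, the $K$-invariant ideal $I_0=\bigcap_{\chi\in K}\chi(I)$ is not contained in $\p$. An invariant ideal is generated by its fixed points, so $I_0\cap A_M\not\subseteq\p$.

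(2) Let $X=\{\chi\in K:\operatorname{Re}\chi(g)\leq0\}$ and $J=\bigcap_{\chi\in X}\chi^{-1}(\p)$. We have $X=X^{-1}$ and $X\cap K_\sigma=\emptyset$, so $\sigma(J)\neq0$ by \eqref{eq:compact}. The open set $U=\{\chi:\sigma(\chi(J))\neq0\}$ therefore contains the identity and misses $X$. Let $(e_i)$ be a sequential approximate unit for $J$. Then $\sigma(\chi(e_i))\to1$ strongly for $\chi\in U$, and $\sigma(\chi(e_i))=0$ for $\chi\notin U$. By dominated convergence,
\[
\sigma\Big(\int_K\chi(e_iu_g)\,d\chi\Big)\longrightarrow\Big(\int_U\chi(g)\,d\chi\Big)\sigma(g)
\]
in the weak operator topology. The left side lies in $\sigma(A_M)$, and the scalar on the right has positive real part.

(3) Take $a\in J$ with $\|\sigma(a)\|=1$. Let $\Omega$ consist of $a$ and a finite $1/4$-dense subset of the compact set $\{\chi(a):\chi\in X\}\subseteq\p$. For $\sigma'$ as in (3) we have $\|\sigma'(a)\|>3/4$, while $\|\sigma'(\chi(a))\|\leq1/2$ for $\chi\in X$. So $K_{\sigma'}$ misses $X$. Then $\{\chi(g):\chi\in K_{\sigma'}\}$ is a subgroup of $\T$ inside the open right half plane, and it is trivial.
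\end{proof}

We can now remove a finitely generated virtually abelian quotient.

\begin{proposition}\label{prop:top}
Assume \textup{(U$_{k-1}$)}. Let $(P,N,Y)$ be a triple, and let $M\leq M_1\leq N$ be normal subgroups of $P$. Suppose that $M$ has derived length at most $k-1$, that $N/M_1$ is finitely generated abelian, and that $\sigma(M_1)\subseteq\sigma(A_M)''$ for every representation $\sigma$ in $Y$. Then $A_P[Y]\in\cNq$.
\end{proposition}
\begin{proof}
The hypotheses pass to invariant locally closed subsets. So by Lemma \ref{lem:local} we may assume $Y\neq\emptyset$, and we need only find a nonempty invariant open set whose algebra is in $\cN$.

Use the dual action of $N/M_1$ on $A_N$. For $\q=\ker\sigma$, write $K_\q$ and $N_\q$ for the groups $K_\sigma$ and $N_\sigma$. Since $N/M_1$ is Noetherian, there is a regular point $\p$ of $Y$ such that $N_\p$ is maximal among the groups $N_\q$ with $\q$ regular. By Lemma \ref{lem:stab} we may assume that $P$ fixes $\p$. Then $P$ normalizes $K_\p$ and $N_\p$.

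Apply Lemma \ref{lem:dual}(3) to finitely many generators of $N_\p/M_1$. We get an invariant open neighborhood $W$ of $\p$ in $Y$ with $N_\p\subseteq N_\q$ for all $\q\in W$. By maximality, equality holds at the regular points of $W$. So $K_\p$ fixes a dense subset of $W$, and the closure $\overline{W}$ in $\Prim(A_N)$ is $K_\p$-invariant. The set $\overline{W}\setminus W$ is closed and $K_\p$ is compact. Hence
\[
W_0=\overline{W}\setminus K_\p(\overline{W}\setminus W)
\]
is an open neighborhood of $\p$ in $W$. It is invariant under both $P$ and $K_\p$.

Write $A_N[W_0]=J/I$, with ideals $I\subseteq J$ that are invariant under $P$ and $K_\p$. These ideals are generated by their intersections with the fixed point algebra $A_{N_\p}$. Let $Y'\subseteq\Prim(A_{N_\p})$ be the locally closed set defined by these intersections. Then $A_P[W_0]=A_P[Y']$ is a twisted crossed product of $A_{N_\p}[Y']$ by $P/N_\p$.

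By (E), each representation $\rho$ in $Y'$ is contained in the restriction of a representation $\sigma$ in $W_0$. Lemma \ref{lem:dual}(2) gives
\[
\sigma(N_\p)\subseteq\sigma(A_{M_1})''=\sigma(A_M)''.
\]
It follows that $\rho$ is irreducible on $A_M$. Thus $Y'$ is $M$-irreducible. By (U$_{k-1}$) we have $A_{P'}[Y']\in\cN$ whenever $P'/N_\p$ is a finite subgroup of $P/N_\p$. Theorem \ref{thm:BC} now gives $A_P[W_0]\in\cN$.
\end{proof}

\section{Homogeneity of normalizers}\label{sec:hom}
Throughout this section, $(P,N,Y)$ is a triple and $L\leq N$ is a normal subgroup of $P$. We assume that $N/L$ is finitely generated and that $Y$ is $L$-irreducible, and we set $M=[L,L]$.

\subsection{A single representation}
Fix a representation $\sigma$ in $Y$ on a Hilbert space $\cH$, and put
\[
C=\sigma(A_L),\qquad R=\sigma(A_M),\qquad v_g=\sigma(g).
\]
Define $K_\sigma$ and $L_\sigma$ from the irreducible representation $\sigma|_{A_L}$ and the dual action of $L/M$. We write the abelian group $\Lambda=L/L_\sigma$ additively, and we denote the class of $g\in L$ by $\bar g$. Since $N$ preserves $\ker\sigma|_{A_L}$, it normalizes $L_\sigma$. So $N/L$ acts on $\Lambda$ by conjugation.

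The group $K_\sigma$ acts on $C$, and it acts on $\Mloc(C)$, though not continuously. An element $x$ is \textbf{homogeneous of degree} $\lambda\in\Lambda$ if $\chi(x)=\chi(\lambda)x$ for all $\chi\in K_\sigma$. The elements of $Rv_g$ have degree $\bar g$. The elements of $C$ of degree zero form $\sigma(A_{L_\sigma})$, which lies in $R''$ by Lemma \ref{lem:dual}(2).

For an ideal $F$ of $R$, let $p(F)$ be the projection onto $\overline{F\cH}$. It is central in $R''$. Since $C$ is irreducible, $p(F)=1$ whenever $F$ is nonzero and $L$-invariant.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item Every nonzero ideal of $\sigma(A_N)$ or of $C$ has nonzero intersection with $R$.
\item We have $v_z\in\Mloc(C)$ for all $z\in N$.
\item Let $x_1,\dots,x_m\in\Mloc(C)$, let $F$ be a nonzero ideal of $R$, and let $\varepsilon>0$. Then there is a positive $e\in F$ of norm one with $\operatorname{dist}(x_ie,C)<\varepsilon$ for all $i$.
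\item Every element of $\Mloc(C)$ of degree zero lies in $R''$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The representation $\sigma$ is irreducible on $A_H$ whenever $L\leq H\leq N$. Apply Lemma \ref{lem:dual}(1) successively along the derived series of $N/L$, and then to $M\leq L$.

(2) Since $Y$ is locally closed, $\sigma(A_N)$ has a nonzero ideal $C_0$ whose irreducible representations are all in $Y$. By (1), the ideal $C_0\cap C$ of $C$ is nonzero. Let $\rho$ be an irreducible representation of $C$ that does not vanish on it. By (E), $\rho$ is contained in the restriction of a representation in $Y$. That restriction is irreducible, so it equals $\rho$. Hence $\rho\circ\Ad v_z$ is equivalent to $\rho$, and Theorem \ref{thm:OP} applies.

(3) Choose a nonzero ideal $J$ of $C$ such that each $x_i$ is within distance less than $\varepsilon$ of $\mathcal{M}(J)$. By (1) we have $p(J\cap R)=1$, so $J\cap F\neq0$. Take $e\in J\cap F$.

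(4) Let $x$ have degree zero. Choose $J$ and $y\in\mathcal{M}(J)$ with $\|x-y\|<\varepsilon$. Let $(r_i)$ be an approximate unit for $J\cap R$, so that $r_i\to1$ strongly. Then $xr_i$ is within $\varepsilon$ of $\int_{K_\sigma}\chi(yr_i)\,d\chi$, which lies in $R''$. Passing to a weak limit point gives $\operatorname{dist}(x,R'')\leq\varepsilon$.
\end{proof}

\begin{definition}
For a nonzero ideal $F$ of $R$, the \textbf{return set} of $F$ is
\[
\Ret(F)=\{\bar g: g\in L,\ F\cap gF\neq0\}\subseteq\Lambda .
\]
\end{definition}

Return sets contain $0$ and are monotone in $F$. We have $\Ret(zF)=z\Ret(F)$ for $z\in N$. In particular, $\Ret(gF)=\Ret(F)$ for $g\in L$. We need two more properties.
\begin{itemize}
\item[(R1)] Given nonzero ideals $F_1$ and $F_2$, there is a nonzero ideal $F$ with $\Ret(F)\subseteq\Ret(F_1)\cap\Ret(F_2)$. Indeed, $F=F_1\cap gF_2$ is nonzero for some $g\in L$, because $C$ is irreducible.
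\item[(R2)] If $g\in L$ and $F\cap gF\neq0$, then $\Ret(F\cap gF)+\bar g\subseteq\Ret(F)$. This is immediate from the definition.
\end{itemize}
For a positive contraction $e\in R$ with $\|e\|>1/2$, let $F_e$ be the ideal of $R$ generated by $(e-1/2)_+$.

\begin{lemma}\label{lem:returns}
Let $z\in N$, let $e$ be as above, and let $S\subseteq\Lambda$ be finite. Suppose $w\in C$ is a sum of homogeneous elements with degrees in $S$, and $\|v_ze-w\|\leq1/10$. Then
\[
(z-1)\Ret(F_e)\subseteq S-S.
\]
\end{lemma}
\begin{proof}
Put $f=(e-1/2)_+$, and choose a positive $h\in C^*(1,e)$ with $\|h\|\leq2$ and $ehf=f$. Suppose $F_e\cap gF_e\neq0$. Then $x=frv_gf$ is nonzero for some $r\in R$. We have $x=e(hxh)e$, so
\[
\|v_zxv_z^*-w(hxh)w^*\|\leq\tfrac1{10}\big(2+\tfrac1{10}\big)\cdot4\|x\|<\|x\| .
\]
The element $v_zxv_z^*$ has norm $\|x\|$ and is homogeneous of degree $z\bar g$. The element $w(hxh)w^*$ is a sum of homogeneous elements with degrees in $\bar g+S-S$. The projection of $C$ onto its elements of degree $z\bar g$ is contractive. Therefore $z\bar g\in\bar g+S-S$.
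\end{proof}

\begin{lemma}\label{lem:finiteindex}
There are a nonzero ideal $F$ of $R$ and a finite index subgroup $N_1\supseteq L$ of $N$ that fixes $\Ret(F)$ pointwise.
\end{lemma}
\begin{proof}
Let $z_1,\dots,z_m$ be a symmetric set of generators for $N$ modulo $L$. By Lemma \ref{lem:basic}(2),(3) and Lemma \ref{lem:returns}, there is a nonzero ideal $F$ for which all the sets
\[
\Delta_i=(z_i-1)\Ret(F)
\]
are finite. Choose $F$ so that $\sum_i|\Delta_i|$ is as small as possible. Then $(z_i-1)\Ret(F')=\Delta_i$ for every nonzero ideal $F'$ with $\Ret(F')\subseteq\Ret(F)$.

Applying $z_i-1$ to (R2) now gives $\Delta_i+\Delta_i\subseteq\Delta_i$. So $\Delta_i$ is a finite subgroup of $\Lambda$. By (R1) there is an $F'$ with $\Ret(F')\subseteq\Ret(F)\cap z_i^{-1}\Ret(F)$. Hence $\Delta_i$ lies in the subgroup $\Lambda_0$ generated by $\Ret(F)$. The finite group $\Delta=\sum_i\Delta_i$ thus satisfies
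\[
(z_i-1)\Lambda_0\subseteq\Delta\subseteq\Lambda_0\qquad(1\leq i\leq m).
\]
It follows that $\Lambda_0$ and $\Delta$ are $N$-invariant, and that $N$ acts trivially on $\Lambda_0/\Delta$.

Let $N_0$ be the finite index subgroup of $N$ that fixes $\Delta$ pointwise. The map $z\mapsto(z-1)|_{\Lambda_0}$ is a homomorphism from the finitely generated group $N_0/L$ to $\Hom(\Lambda_0,\Delta)$. The target is abelian of finite exponent, so the image is finite. Let $N_1/L$ be the kernel.
\end{proof}

\begin{lemma}\label{lem:homog}
Let $F$ be a nonzero ideal of $R$, and suppose $z\in N$ fixes $\Ret(F)$ pointwise. Then there is $\lambda\in\Lambda$ such that every element of $v_zF$ is homogeneous of degree $\lambda$.
\end{lemma}
\begin{proof}
For $\chi\in K_\sigma$, consider the unitary $y_\chi=v_z^*\chi(v_z)\in\Mloc(C)$. Let $x\in Rv_g$ with $\bar g\in\Ret(F)$. Then $x$ and $v_zxv_z^*$ have the same degree. Applying $\chi$ to $v_zxv_z^*$ therefore gives $\chi(v_z)x\chi(v_z)^*=v_zxv_z^*$. That is, $y_\chi$ commutes with $x$.

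Hence $y_\chi$ commutes with the hereditary subalgebra $\overline{FCF}$, which acts irreducibly on $p(F)\cH$. So $y_\chi p(F)=c(\chi)p(F)$ for a scalar $c(\chi)\in\T$, and
\[
\chi(v_zx)=c(\chi)v_zx\qquad(x\in F).
\]
This identity shows that $c:K_\sigma\to\T$ is a homomorphism. By Lemma \ref{lem:basic}(3) there are $e\in F$ of norm one and $a\in C$ with $\|v_ze-a\|<1/4$. Then
\[
|c(\chi)-1|\leq\tfrac12+\|\chi(a)-a\|<1
\]
for $\chi$ near the identity. So $c$ is continuous, and it is given by an element $\lambda\in\Lambda$.
\end{proof}

The last result of this subsection turns an approximate relation into an exact one.

\begin{corollary}\label{cor:near}
Let $z\in N$, and let $e\in R$ be a positive contraction with $\|e\|>1/2$. If $\|v_ze-w\|\leq1/10$ for some $w\in\sigma(A_{L_\sigma})$, then $v_zp(F_e)\in R''$.
\end{corollary}
\begin{proof}
Lemma \ref{lem:returns} with $S=\{0\}$ shows that $z$ fixes $\Ret(F_e)$ pointwise. Let $\lambda$ be the degree of $v_zF_e$ given by Lemma \ref{lem:homog}. Take $f$ and $h$ as in the proof of Lemma \ref{lem:returns}. Then $\|v_zf-whf\|\leq\|f\|/5$, and $whf$ has degree zero. So $|\chi(\lambda)-1|\leq2/5$ for all $\chi\in K_\sigma$, which forces $\lambda=0$. Lemma \ref{lem:basic}(4) now gives $v_zF_e\subseteq R''$.
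\end{proof}

\subsection{A neighborhood of a regular point}
For a representation $\sigma$ and an ideal $E$ of $A_M$, we write $p_\sigma(E)$ for the projection $p(\sigma(E))$.

\begin{proposition}\label{prop:spread}
Let $\p$ be a regular point of $Y$ that is fixed by $P$. There exist
\begin{itemize}
\item a finite index normal subgroup $N_1$ of $P$ with $L\leq N_1\leq N$,
\item finite sets $Z\subseteq N_1$ and $T\subseteq P$ with $N_1=\langle L,Z\rangle$ and $P=TN_1$,
\item an ideal $E\not\subseteq\p$ of $A_M$, and
\item an invariant open neighborhood $V$ of $\p$ in $Y$
\end{itemize}
such that every representation $\sigma$ in the closure $\overline{V}\subseteq\Prim(A_N)$ with $\sigma(E)\neq0$ has the following properties.
\begin{enumerate}
\item[(i)] The restriction of $\sigma$ to $A_L$ is irreducible.
\item[(ii)] We have $\sigma(z)p_\sigma(E)\in\sigma(A_M)''$ for all $z\in Z$.
\item[(iii)] We have $\sigma(E\cap tE)\neq0$ for all $t\in T$.
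\end{enumerate}
\end{proposition}
\begin{proof}
Let $\sigma_0$ be an irreducible representation with kernel $\p$. Take $F$ and $N_1$ from Lemma \ref{lem:finiteindex} for $\sigma_0$, and replace $N_1$ by its normal core in $P$. Choose a finite set $Z$ that generates $N_1$ modulo $L$. By Lemma \ref{lem:homog} we may multiply each $z\in Z$ on the left by an element of $L$ so that $\sigma_0(z)F$ has degree zero.

By Lemma \ref{lem:basic}(3) there is a positive $e\in F$ of norm one such that each $\sigma_0(z)e$ is at distance less than $1/10$ from $\sigma_0(A_L)$. Averaging over $K_{\sigma_0}$, we may take the approximants in $\sigma_0(A_{L_{\sigma_0}})$. Lift $e$ to a positive contraction $a\in A_M$. Then there are finite sums $b_z=\sum_gd_{z,g}u_g$, with $d_{z,g}\in D$ and $g\in L_{\sigma_0}$, such that
\[
\|\sigma_0(u_za-b_z)\|<1/10\qquad(z\in Z).
\]
Let $E_0$ be the ideal of $A_M$ generated by $(a-1/2)_+$.

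Since $P$ fixes $\p$, we have $\sigma_0(tE_0)\neq0$ for every $t\in P$. By irreducibility on $A_L$, there is then $g\in L$ with $\sigma_0(E_0\cap gtE_0)\neq0$. So we can choose a set $T$ of coset representatives for $N_1$ in $P$ with $\sigma_0(E_0\cap tE_0)\neq0$ for all $t\in T$.

Now use the regularity of $\p$ and Lemma \ref{lem:dual}(3). There is an invariant open neighborhood $W$ of $\p$ in $Y$ such that every representation $\sigma$ in $W$ satisfies
\[
\|\sigma(a)\|>1/2,\qquad\|\sigma(u_za-b_z)\|<1/10,\qquad b_z\in A_{L_\sigma},\qquad\sigma(E_0\cap tE_0)\neq0
\]
for all $z\in Z$ and $t\in T$. By Corollary \ref{cor:near}, properties (i)--(iii) hold for $E_0$ and all $\sigma$ in $W$.

It remains to pass to a closed set. Since $W$ is open in $\overline{Y}$, there is an ideal $J$ of $A_N$ with $W=\{\q\in\overline{Y}:J\not\subseteq\q\}$. By Lemma \ref{lem:basic}(1) there are $x\in J$ and a positive $a'\in A_M$ with $\sigma_0(a')=\sigma_0(x)$ of norm one. Choose an invariant open neighborhood $V\subseteq W$ of $\p$ on which $\|a'-x+\q\|<1/2$. By lower semicontinuity, $\|a'-x+\q\|\leq1/2$ on $\overline{V}$. So if $\q\in\overline{V}$ does not contain $(a'-1/2)_+$, then $x\notin\q$, and hence $\q\in W$.

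Let $E_1$ be the $P$-invariant ideal of $A_M$ generated by $(a'-1/2)_+$. Both $\overline{V}$ and $W$ are invariant. Therefore every representation $\sigma$ in $\overline{V}$ with $\sigma(E_1)\neq0$ is in $W$, and it has $p_\sigma(E_1)=1$. This applies in particular to $\sigma_0$. The ideal $E=E_0\cap E_1$ has the required properties.
\end{proof}

\section{Finitely generated subgroups}\label{sec:fg}
In this section we show that the conclusion of Proposition \ref{prop:spread} is enough to lower the derived length. Let $L\leq N$ be solvable normal subgroups of $P\leq G$, with $P/N$ finite, and let $M=[L,L]$. Let $B$ be a quotient of $A_P$. For $H\leq P$, write $B_H$ for the image of $A_H$, and put $R=B_M$. We still write $u_g$ for the canonical unitaries.

\begin{proposition}\label{prop:descent}
Assume \textup{(U$_{k-1}$)}, and suppose $L$ has derived length at most $k$. Let $E$ be an ideal of $R$. Let $Z\subseteq N$ and $T\subseteq P$ be finite sets with $N=\langle L,Z\rangle$ and $P=TN$. Suppose that every irreducible representation $\sigma$ of $B_N$ with $\sigma(E)\neq0$ satisfies \textup{(i)--(iii)} of Proposition \textup{\ref{prop:spread}}. Then $\overline{EBE}\in\cNq$.
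\end{proposition}
\begin{proof}
Let $\cS$ be the family of irreducible representations of $B_N$ that do not vanish on $E$. By (iii) we have $t^{-1}\cS\subseteq\cS$ for $t\in T$. Since $P=TN$, the family $\cS$ is $P$-invariant.

\medskip\noindent\emph{Step 1: the groups $N^\sigma$.}
For $\sigma\in\cS$ and an ideal $F$ of $R$, put
\[
N(\sigma,F)=\{z\in N:\sigma(z)p_\sigma(F)\in\sigma(R)''\},\qquad N^\sigma=N(\sigma,E).
\]
If $z\in N(\sigma,F)$, then the central projections $p_\sigma(F)$ and $\sigma(z)p_\sigma(F)\sigma(z)^*$ are equivalent in $\sigma(R)''$. So they are equal. It follows that $N(\sigma,F)$ is a group containing $M$. The following properties are clear:
\[
N(g\sigma,gF)=gN(\sigma,F)g^{-1}\quad(g\in P),\qquad
N\Big(\sigma,\overline{\textstyle\sum_iF_i}\Big)=\bigcap_iN(\sigma,F_i).
\]
By (ii) we have $LN^\sigma=N$. We claim that
\begin{equation}\label{eq:shrink}
LN(\sigma,F)=N,\quad F'\subseteq F,\quad\sigma(F')\neq0\quad\Longrightarrow\quad N(\sigma,F')=N(\sigma,F).
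\end{equation}
Certainly $N(\sigma,F')\supseteq N(\sigma,F)$, so it is enough to consider $g\in L\cap N(\sigma,F')$. For $h\in L$ we have $hgh^{-1}\in Mg$, and hence $\sigma(g)p_\sigma(hF')\in\sigma(R)''$. By (i), the central projections $p_\sigma(hF')$ have supremum $1$. So $\sigma(g)\in\sigma(R)''$, which proves \eqref{eq:shrink}.

Apply \eqref{eq:shrink} to the inclusions of $E\cap gE$ in $E$ and in $gE$. For $\sigma\in\cS$ and $g\in P$ we obtain
\begin{equation}\label{eq:conj}
(g\sigma)(E\cap gE)\neq0\quad\Longrightarrow\quad N^{g\sigma}=gN^\sigma g^{-1}.
\end{equation}
Note that $N^{g\sigma}=N^\sigma$ for $g\in N$, since $g\sigma$ and $\sigma$ are then equivalent.

Let $\Gamma_0=\langle M,Z,T\rangle$. Then $P=L\Gamma_0$ and $N=L(\Gamma_0\cap N)$. The identity
\begin{equation}\label{eq:gamma}
N^{\gamma\sigma}=\gamma N^\sigma\gamma^{-1}\qquad(\sigma\in\cS)
\end{equation}
holds for $\gamma\in T$ by (iii) and \eqref{eq:conj}. It holds for $\gamma\in M\cup Z$ because these elements lie in $N^\sigma$. So it holds for all $\gamma\in\Gamma_0$. In particular, $N(\sigma,\gamma E)=N^\sigma$ for $\gamma\in\Gamma_0$. Replacing $E$ by $\overline{\sum_{\gamma\in\Gamma_0}\gamma E}$ therefore changes neither $\cS$ nor the groups $N^\sigma$, and it only enlarges $\overline{EBE}$. From now on we assume that $E$ is $\Gamma_0$-invariant.

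\medskip\noindent\emph{Step 2: approximating subalgebras.}
The group $L/M$ acts on the ideals of $R$. For an orbit $\omega$ of the conjugation action of $N$ on $L/M$, let $E_\omega$ be the $L$-invariant ideal of $R$ generated by the ideals $E\cap\lambda E$ with $\lambda\in\omega$. We have $\gamma E_\omega=E_{\gamma\omega}$ for $\gamma\in\Gamma_0$, so $E_\omega$ is $N$-invariant. Since $\Gamma_0\cap N$ is transitive on $\omega$, for $\sigma\in\cS$ we have
\begin{equation}\label{eq:omega}
\sigma(E_\omega)\neq0\quad\Longrightarrow\quad\sigma(E\cap\lambda E)\neq0\ \text{ for all }\lambda\in\omega .
\end{equation}

The finite group $P/N$ permutes these orbits. Let $\Sigma$ be a finite $P$-invariant set of orbits. For $\Theta\subseteq\Sigma$, put $E_\Theta=\bigcap_{\omega\in\Theta}E_\omega$, with $E_\emptyset=R$. Let $L_\Theta/M$ be the subgroup of $L/M$ generated by the orbits in $\Theta$. Define
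\[
B(\Sigma)=\overline{\operatorname{span}}\,\{E_\Theta u_gu_\gamma:\Theta\subseteq\Sigma,\ g\in L_\Theta,\ \gamma\in\Gamma_0\}.
\]
Conjugation by $\gamma\in\Gamma_0$ sends $E_\Theta$ to $E_{\gamma\Theta}$ and $L_\Theta$ to $L_{\gamma\Theta}$. So $B(\Sigma)$ is a C*-subalgebra of $B$, and it contains $R$. For $g\in L$ and $\gamma\in\Gamma_0$ we have
\[
Eu_gu_\gamma E\subseteq(E\cap gE)u_gu_\gamma ,
\]
and the right side lies in $B(\Sigma)$ once $\Sigma$ contains the orbit of $gM$. Thus $\overline{EBE}$ is the closure of an increasing union of algebras $\overline{EB(\Sigma)E}$. It suffices to show that each of these lies in $\cNq$.

For $\Theta\subseteq\Sigma$, put
\[
F=E\cap E_\Theta,\qquad\Gamma=L_\Theta\cdot\{\gamma\in\Gamma_0:\gamma\Theta=\Theta\}.
\]
Then $\Gamma$ is a group, and it is finitely generated modulo $M$. In Step 3 we show that $\overline{FB_\Gamma F}\in\cNq$ for every $\Theta$. We first check that this completes the proof.

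Let $\pi$ be a $*$-homomorphism on $B(\Sigma)$ with $\pi(E)\neq0$. Choose $\Theta$ maximal with $\pi(E\cap E_\Theta)\neq0$. For $\Theta'\subseteq\Sigma$, $g\in L_{\Theta'}$ and $\gamma\in\Gamma_0$ we have
\[
F\,E_{\Theta'}u_gu_\gamma\,F\subseteq(E\cap E_{\Theta\cup\Theta'\cup\gamma\Theta})\,u_gu_\gamma .
\]
By maximality, $\pi$ vanishes on this set unless $\Theta'\subseteq\Theta$ and $\gamma\Theta=\Theta$. In that case $g\gamma\in\Gamma$. Since also $FB_\Gamma F\subseteq B(\Sigma)$, we conclude that
\[
\pi\big(\overline{FB(\Sigma)F}\big)=\pi\big(\overline{FB_\Gamma F}\big).
\]
This is a nonzero hereditary subalgebra of $\pi(\overline{EB(\Sigma)E})$, and it lies in $\cN$ by Step 3. Every nonzero quotient of $\overline{EB(\Sigma)E}$ arises from such a $\pi$.

The algebra $B(\Sigma)$ is nuclear. Indeed, the same computation with $E_\Theta$ in place of $F$ shows that each of its nonzero quotients has a nonzero hereditary subalgebra that is a quotient of a nuclear algebra $\overline{E_\Theta B_\Gamma E_\Theta}$. So $B(\Sigma)$ has a composition series with nuclear subquotients. Lemma \ref{lem:series} now gives $\overline{EB(\Sigma)E}\in\cNq$.

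\medskip\noindent\emph{Step 3: a virtually abelian quotient of $\Gamma$.}
Fix $\Theta$ with $F\neq0$, and let $\cS'=\{\sigma\in\cS:\sigma(F)\neq0\}$. This family is $\Gamma$-invariant. Put
\[
M_1=\Gamma\cap\bigcap_{\sigma\in\cS'}N^\sigma .
\]
The stabilizer of $\Theta$ in $\Gamma_0$ normalizes $M_1$, by \eqref{eq:gamma}. Suppose $g\in L$ represents an element of an orbit in $\Theta$. Then $g$ normalizes $N^\sigma$ for each $\sigma\in\cS'$, by \eqref{eq:omega} and \eqref{eq:conj}. Hence $M_1$ is normal in $\Gamma$.

The group $M_1$ contains $M$ and $Z$, and $\Gamma\cap N$ is generated by $Z$ and $\Gamma\cap L$. So $(\Gamma\cap N)/M_1$ is abelian. It is finitely generated because $\Gamma\cap N$ has finite index in $\Gamma$.

Let $F'=\overline{\sum_{h\in\Gamma}hF}$. For $\sigma\in\cS'$ and $h\in\Gamma$ we have
\[
N(\sigma,hF)=hN(h^{-1}\sigma,F)h^{-1}\supseteq hM_1h^{-1}=M_1 .
\]
Therefore
\begin{equation}\label{eq:absorb}
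\sigma(M_1)\,p_\sigma(F')\subseteq\sigma(R)''\qquad(\sigma\in\cS').
\end{equation}
The algebra $\overline{F'B_{\Gamma\cap N}}$ is a $\Gamma$-invariant ideal of a quotient of $A_{\Gamma\cap N}$. So it equals $A_{\Gamma\cap N}[Y]$ for a triple $(\Gamma,\Gamma\cap N,Y)$, and $\overline{F'B_\Gamma}$ is a quotient of $A_\Gamma[Y]$.

Let $\rho$ be a representation in $Y$. It is nondegenerate on $F'$. By (E) it is contained in the restriction of some $\sigma\in\cS'$, on a subspace of the range of $p_\sigma(F')$. So \eqref{eq:absorb} gives $\rho(M_1)\subseteq\rho(A_M)''$. The group $M$ has derived length at most $k-1$, and Proposition \ref{prop:top} yields $A_\Gamma[Y]\in\cNq$. Hence $\overline{F'B_\Gamma}$ and its hereditary subalgebra $\overline{FB_\Gamma F}$ lie in $\cNq$.
\end{proof}

\section{The universal coefficient theorem}
We can now carry out the induction.

\begin{theorem}\label{thm:induction}
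The statement \textup{(U$_k$)} holds for every $k\geq0$.
\end{theorem}
\begin{proof}
Suppose first that $k=0$, so that $A_L=D$. Every representation $\sigma$ in $Y$ is irreducible on the type I algebra $D$. So $\sigma(A_N)$ contains the compact operators, and so do its nonzero ideals. Hence $A_N[Y]$ is type I. The algebra $A_P[Y]$ embeds in a matrix algebra over $A_N[Y]$. It is therefore type I as well, and it lies in $\cNq$.

Now let $k\geq1$ and assume (U$_{k-1}$). We first reduce to the case where $N/L$ is finitely generated. Write $P$ as an increasing union of subgroups $P_i\supseteq L$ with $P_i/L$ finitely generated, and let $N_i=N\cap P_i$. Write $A_N[Y]=J/I$, and let $Y_i\subseteq\Prim(A_{N_i})$ correspond to $(J\cap A_{N_i})/(I\cap A_{N_i})$. By (E), each $Y_i$ is $L$-irreducible. The algebra $A_P[Y]$ is the closure of the increasing union of the images of the algebras $A_{P_i}[Y_i]$. So it suffices to treat the triples $(P_i,N_i,Y_i)$, and we assume that $N/L$ is finitely generated.

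The hypotheses pass to invariant locally closed subsets of $Y$, and to subgroups of $P$ that contain $N$. By Lemmas \ref{lem:local} and \ref{lem:stab}, we may therefore assume that $Y$ has a regular point $\p$ fixed by $P$. We need only find an invariant open neighborhood of $\p$ whose algebra is in $\cN$.

Take $N_1,Z,T,E,V$ from Proposition \ref{prop:spread}. Let $B=A_P[\overline{V}]$, which is a quotient of $A_P$, and identify $E$ with its image in $B$. By (E) and (i), every irreducible representation of $B_{N_1}$ that does not vanish on $E$ is the restriction of a representation in $\overline{V}$. So it satisfies (i)--(iii). Proposition \ref{prop:descent}, applied with $N_1$ in place of $N$, gives $\overline{EBE}\in\cNq$.

The ideal of $B$ generated by $E$ is Morita equivalent to $\overline{EBE}$. It has the form $A_P[U]$, where $U$ is an invariant open neighborhood of $\p$ in $\overline{V}$. Then $U\cap V$ is an invariant open neighborhood of $\p$ in $Y$. Its algebra $A_P[U\cap V]$ is an ideal of $A_P[U]$, so it lies in $\cN$.
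\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be a countable group whose finitely generated subgroups are virtually solvable. Suppose $G$ has a twisted action on a separable type \textup{I} C*-algebra $D$. Then every quotient of $D\rtimes G$, and every ideal of such a quotient, satisfies the UCT.
\end{theorem}
\begin{proof}
We must show that $D\rtimes G\in\cNq$. By the stabilization trick we may assume that the action is untwisted. Since $D\rtimes G$ is an ideal in the crossed product of the unitization, we may assume that $D$ is unital. Passing to an increasing union, we may assume that $G$ is virtually solvable.

Let $N$ be a solvable normal subgroup of finite index in $G$. The set $Y=\Prim(A_N)$ is trivially $N$-irreducible. Theorem \ref{thm:induction}, with $P=G$ and $L=N$, gives $D\rtimes G=A_G[Y]\in\cNq$.
\end{proof}

\begin{corollary}\label{cor:groups}
Let $G$ be a countable group of one of the following kinds:
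\begin{enumerate}
\item a virtually solvable group;
\item an amenable subgroup of $GL(n,\mathbb{F})$ for some field $\mathbb{F}$;
\item a wreath product $F\wr H$, with $F$ finite and $H$ virtually solvable.
\end{enumerate}
Then $C^*(\pi(G))$ satisfies the UCT for every unitary representation $\pi$ of $G$.
\end{corollary}
\begin{proof}
Case (1) is Theorem \ref{thm:main} with $D=\mathbb{C}$. So is case (2), since finitely generated amenable linear groups are virtually solvable \cite{Tits}. For (3), note that every matrix algebra is spanned by the finite solvable group generated by $-1$ and the clock and shift matrices. Hence $C^*(F)$ is a quotient of $C^*(S)$ for some finite solvable group $S$. Then $C^*(F\wr H)$ is a quotient of $C^*(S\wr H)$, and $S\wr H$ is virtually solvable.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} also holds for the C*-algebra of a separable Fell bundle over $G$ with type I unit fibre. In particular it holds for partial actions. Such an algebra is Morita equivalent to an ordinary crossed product. The coefficient algebra of that crossed product is generated by ideals Morita equivalent to the unit fibre \cite[Section 7]{KM}, so it is type I.
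\end{remark}

\section{Classification}\label{sec:class}
We now combine the UCT with the known regularity and embedding theorems.

\begin{theorem}\label{thm:classification}
Let $G$ be as in Theorem \textup{\ref{thm:main}} or Corollary \textup{\ref{cor:groups}}, and let $B$ be an infinite dimensional simple quotient of $C^*(G)$.
\begin{enumerate}
\item The algebra $B\otimes\cZ$ is classifiable and approximately subhomogeneous. In particular, $B$ is classifiable if and only if it is $\cZ$-stable.
\item If $C^*(G)$ has finite nuclear dimension, then $B$ is classifiable and approximately subhomogeneous. This applies to every virtually polycyclic group. It also applies to $F\wr H$ when $F$ is finite and $H$ is finitely generated and virtually nilpotent.
\end{enumerate}
\end{theorem}
\begin{proof}
The algebra $B$ is unital, separable and nuclear, and we have shown that it satisfies the UCT. So does the KK-equivalent algebra $B\otimes\cZ$. Since $G$ is amenable, some state on $B$ is invariant under conjugation by $G$, and such a state is a trace. Theorem \ref{thm:class} gives (1).

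Finite nuclear dimension passes to quotients \cite{WZ}. For unital, separable, simple, infinite dimensional C*-algebras it implies $\cZ$-stability \cite{Winter}. The groups named in (2) have C*-algebras of finite nuclear dimension by \cite[Theorems A and C]{EW}.
\end{proof}

Theorem \ref{thm:main} also has consequences that need neither simplicity nor regularity. Schafhauser \cite[Theorem A]{Sch} proved that a separable exact C*-algebra with the UCT and a faithful amenable trace embeds in a unital simple AF algebra with a unique trace, in a trace preserving way. Every trace on a nuclear C*-algebra is amenable, and a trace is faithful on the image of its GNS representation. We obtain the following.

\begin{corollary}
Let $G$ be as in Theorem \textup{\ref{thm:classification}}, and let $\pi_\tau$ be the GNS representation of a tracial state $\tau$ on $C^*(G)$. Then $C^*(\pi_\tau(G))$ has a trace preserving embedding into a unital simple AF algebra with a unique trace. In particular, it is quasidiagonal.
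\end{corollary}

\section{A simple C*-algebra generated by a representation of a metabelian group that is not classifiable}\label{sec:limits}
One might hope that $\cZ$-stability in Theorem \ref{thm:classification}(1) is automatic, as it is for polycyclic groups. It is not. Giol and Kerr \cite{GK} constructed a minimal homeomorphism of a compact metrizable space $X$ such that the simple algebra $C(X)\rtimes\Z$ is not $\cZ$-stable. Choose a countable $\Z$-invariant group $\Lambda$ of unitaries that generates $C(X)$. Then $C(X)\rtimes\Z$ is a quotient of the C*-algebra of the metabelian group $\Lambda\rtimes\Z$. So of the two tests in Theorem \ref{thm:class}, solvable groups always pass one and can fail the other.

\begin{remark}
The type I hypothesis in Theorem \ref{thm:main} cannot be weakened to $D\in\cNq$ without solving the UCT problem. Barlak and Szab\'o \cite[Theorem 4.17]{BS} showed that this problem is equivalent to the case where $D=\mathcal{O}_2$ and $G$ has prime order.

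We do not know whether Theorem \ref{thm:main} holds for all elementary amenable groups. The proof uses the dual group of $L/[L,L]$ at each stage, and we have no substitute for Lemma \ref{lem:finiteindex} when $L$ is an arbitrary locally finite group.
\end{remark}

\end{document}
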